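\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\calC}{\mathcal C}
\newcommand{\calT}{\mathcal T}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\nrm}[1]{\Vert#1\Vert}

\begin{document}

\title{The incompressible Euler equations under axial symmetry:\\ collision of fluid particles in finite time}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that distinct particles of an ideal fluid can meet at the first singular time. For every $\alpha<\frac13$ we construct a finite-energy $C^{1,\alpha}$ solution of the unforced Euler equations in $\R^3$ whose flow map sends a segment of positive length to a single point in finite time. The velocity stays bounded in $C^\gamma$, with $\gamma<1$ arbitrary, and the vorticity obeys a Type I bound. The solution is axisymmetric without swirl, and the range of $\alpha$ is optimal in this class. As a consequence, smooth scalars carried by the flow become discontinuous in finite time, and so does the velocity of a classical Euler solution in four dimensions.
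\end{abstract}

\tableofcontents

\section{Introduction}

This paper concerns the particle trajectories of solutions to the incompressible Euler equations in $\R^3$,
\begin{equation}\label{eq:euler}
\partial_t u+u\cdot\nabla u=-\nabla P,\qquad \nabla\cdot u=0 .
\end{equation}
The vorticity $\omega=\nabla\times u$ satisfies
\begin{equation}\label{eq:vort}
\partial_t\omega+u\cdot\nabla\omega=\omega\cdot\nabla u,\qquad
u(x)=\frac1{4\pi}\int_{\R^3}\omega(y)\times\frac{x-y}{|x-y|^3}\,dy ,
\end{equation}
and the flow map is defined by $\partial_t\Phi(t,\xi)=u(t,\Phi(t,\xi))$, $\Phi(0,\xi)=\xi$. A compactly supported, divergence-free $\omega_0\in C^\alpha$ generates a unique finite-energy $C^{1,\alpha}$ solution on a maximal interval $[0,T)$. For $t<T$ the map $\Phi(t,\cdot)$ is a diffeomorphism. It is now known that $T$ can be finite. We ask whether the description of the fluid as a continuum of distinct particles can itself fail at time $T$.

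\begin{definition}
A solution on $[0,T)$ has a \emph{collision} at time $T$ if there are $\xi\ne\xi'$ such that $\Phi(t,\xi)$ and $\Phi(t,\xi')$ converge to the same point as $t\to T$.
\end{definition}

A collision forces $\int_0^T\nrm{\nabla u}_{L^\infty}dt=\infty$. It asks for much more than this, however. The compression has to act coherently, up to time $T$, across the whole gap between two fixed particles.

\subsection{Axial symmetry and collisions}

Write $r=(x_1^2+x_2^2)^{1/2}$ and $z=x_3$. A velocity field is \emph{axisymmetric without swirl} if $u=u^r(r,z)e_r+u^z(r,z)e_z$. Its vorticity then has the form
\begin{equation}\label{eq:f}
\omega=fJ,\qquad J(x)=(x_2,-x_1,0),
\end{equation}
with a scalar $f=f(t,r,z)$, and \eqref{eq:vort} becomes
\begin{equation}\label{eq:transport}
\partial_tf+u\cdot\nabla f=0 .
\end{equation}
We take $f$ odd in $z$ and nonnegative for $z>0$. This describes two vortices that approach each other head-on along the axis. In this symmetry class, finite-energy $C^{1,\alpha}$ solutions with compactly supported vorticity are global when $\alpha\ge\frac13$. See Danchin \cite{Dan} for $\alpha>\frac13$ and Shao, Wei and Zhang \cite[Remark 1.4]{SWZ0} for the endpoint.

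Our starting point is the work of Elgindi and Jeong \cite{EJ} on flows with octahedral symmetry. They found explicit solutions in a fundamental domain that are linear in $x$ and blow up in finite time. In one of them, the solution with $\lambda=\mu=3/(1-t)$ in \cite[Section 5.1]{EJ}, an entire edge of the domain is contracted by the factor $(1-t)^2$. Thus all the particles on that edge collide. This solution has infinite energy. The cut-off argument of \cite{EJ} produces blow-up with finite energy, but it retains the behavior of the linear solution only at the vertex. One is led to ask whether an actual collapse is compatible with finite energy, and with the absence of walls.

Collisions are known in several neighboring problems. A water wave can touch itself \cite{CCFGG}. For the modified SQG equation in a half-plane \cite{KRYZ} and for a hyperbolic model of the Boussinesq system \cite{KT}, blow-up is proved by driving a front toward its mirror image. For the Euler equations in the bulk of a fluid, the results we know of go in the opposite direction. A smooth interface between two fluids cannot touch itself \cite{FIL}. A material tube cannot collapse uniformly, and fluid cannot be expelled in a ``squirt'', while $\int\nrm{u}_{L^\infty}dt$ is finite \cite{CF,CFL}. These results leave open a collision at a single point. We are not aware of any earlier example of a collision for a classical finite-energy solution of \eqref{eq:euler}.

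\subsection{Main results}

\begin{mainthm}[Finite-time collision]\label{thm:A}
Let $0<\alpha<\frac13$ and $0<\gamma<1$. There is a solution
\[
u\in C([0,1);C^{1,\alpha}(\R^3))\cap C([0,1];L^2\cap C^\gamma(\R^3))
\]
of \eqref{eq:euler}, axisymmetric without swirl, with the following properties.
\begin{enumerate}
\item The initial vorticity is compactly supported, is $C^\infty$ away from the axis, and vanishes in the slab $\{|z|<1\}$.
\item The flow map extends continuously to $[0,1]\times\R^3$. There is $z_*\ge1$ such that $\Phi(1,\cdot)$ maps the whole segment
\[
\Sigma=\{r=0,\ |z|\le z_*\}
\]
to the origin, and maps $\R^3\setminus\Sigma$ homeomorphically onto $\R^3\setminus\{0\}$.
\item The distance between the upper and lower halves of $\supp\omega(t)$ tends to zero as $t\to1$.
\item For all $t<1$ and $x\in\R^3$,
\[
|\omega(t,x)|\le C\min\Big\{\frac1{1-t},\ \frac1{|x|^{1-\gamma}}\Big\}.
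\]
\end{enumerate}
\end{mainthm}

Once particles collide, the quantities they carry lose continuity, and not only differentiability.

\begin{mainthm}[Formation of discontinuities]\label{thm:B}
Let $u$ be as in Theorem \ref{thm:A}. Let $\Theta_0\in C_c^\infty(\R^3)$ be nonconstant on $\Sigma$, and let $\Theta$ solve $\partial_t\Theta+u\cdot\nabla\Theta=0$ with datum $\Theta_0$. Then $\Theta(t)$ converges in $L^2$ as $t\to1$, and the limit has no continuous representative. In particular, $(u,\Theta)$ is a finite-energy $C^{1,\alpha}$ solution of the Euler equations on $\R^3\times\mathbb T$ whose velocity is discontinuous at its first singular time.
\end{mainthm}

\begin{remark}
Some comments on these statements are in order.
\begin{itemize}
\item The range $\alpha<\frac13$ is optimal for swirl-free flows, by the global regularity results quoted above. The range $\gamma<1$ is optimal for all flows, since a uniformly Lipschitz velocity has an injective flow.
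\item The velocity is bounded and the energy is conserved up to $t=1$. So the uniformity assumed in \cite{CF}, and the loss of volume in \cite{CFL}, cannot be dispensed with, even for solutions of \eqref{eq:euler}.
\item Reversing time gives a finite-energy solution with $C^\gamma$ datum that is $C^{1,\alpha}$ for every $t\in(0,1]$. A continuum of its trajectories issue from a single point.
\item The data are not smooth on the axis. We do not prove that collisions occur for $C^\infty$ data, and we make no claim of stability.
\end{itemize}
\end{remark}

\subsection{Ideas of the proof}

\noindent(1) \emph{A slowly varying strain.} Suppose that $|\omega|\approx\eps|x|^{-\eps}$ on a cone around the diagonal $r=z$, at all scales between $\ell(t)$ and $1$. About $1/\eps$ dyadic scales then contribute to the strain at any given scale. For $|x|\ge\ell(t)$ one expects
\[
u(x)\approx A\,(x_1,x_2,-2x_3),\qquad A\approx|x|^{-\eps},
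\]
with a small relative error. Expansions of this type go back to the Key Lemma of Kiselev and \v Sver\'ak \cite{KS}; see also \cite[Section 2]{EJ}. The use of a small exponent to make the leading term dominant is due to Elgindi \cite{E}. If $\ell(t)\to0$ as $t\to1$, and the strain at scale $\ell(t)$ exceeds $|\ell'/\ell|$, then a particle on the axis that starts below $\ell(0)$ stays below $\ell(t)$. This is the collision.

\medskip
\noindent(2) \emph{A transported majorant.} The difficulty is to keep vorticity on the cone, because the same strain sweeps it away very quickly. We do not choose the initial datum in advance. Instead, we fix a function $k(t,x)$ that describes the vorticity we need. Given a flow $\Phi$, we assign to each particle the largest value of $k$ that it ever meets:
\[
g(\xi)=\sup_{0\le s<1}k(s,\Phi(s,\xi)).
\]
Transporting $g$ gives a solution of \eqref{eq:transport} that lies above $k$ at all times. The lower bound on the strain is therefore automatic, and only upper bounds remain to be proved. A fixed point of this procedure is a solution of the Euler equations. Schauder's theorem was used in \cite{SWZZ} to construct self-similar profiles. We have not seen the transported majorant used before.

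\medskip
\noindent(3) \emph{Upper bounds.} Before a particle reaches the cone, $r^2z$ is almost conserved along its path. A particle starting at height $z\approx\ell(0)$ and at a small distance $r$ from the axis thus meets the cone at scale about $r^{2/3}$. It must carry $f\approx r^{-2/3}$, that is, $|\omega_0|\approx r^{1/3}$. This is the source of the exponent $\frac13$. After crossing the cone, the vorticity forms a thin sheet whose shape we do not control. We estimate it in a weighted $L^q$ norm with $2<q<3$, which suffices because of the axial symmetry.

\subsubsection*{Other blow-up results for the 3D Euler equations}

Blow-up in $\R^3$ from $C^{1,\alpha}$ data with small $\alpha$ was proved by Elgindi \cite{E}; see also \cite{EGM,CMZ}. The full swirl-free range $\alpha<\frac13$ was reached by Shkoller \cite{Sh}, Chen \cite{Ch}, Shao, Wei, Zhang and Zhang \cite{SWZZ}, and Bang and Cheskidov \cite{BC}. These four works are the closest to ours in their setting, and blow-up in this range is not itself new. For smooth data, blow-up was proved in a cylinder by Chen and Hou \cite{CH}, in $\R^3$ by OpenAI \cite{OAI} (see the exposition \cite{Z}), on the torus in \cite{ABC}, and for axisymmetric flows away from any wall in \cite{SWZ,BCH}. The singularities in these works are exhibited through the growth of derivatives of the velocity. To our knowledge, none of them is shown to bring two distinct particles together. We do not use any of these results.

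\subsubsection*{Organization of the paper}

Section \ref{sec:exp} introduces a class of vorticities and expands the corresponding velocity. Section \ref{sec:traj} estimates the trajectories. The solution is constructed in Section \ref{sec:constr}, and Theorems \ref{thm:A} and \ref{thm:B} are proved in Section \ref{sec:coll}.

\subsubsection*{Notations}

\begin{itemize}
\item The parameter $\eps>0$ is always assumed smaller than a suitable absolute constant. We set
\[
\delta=\eps^{1/2},\qquad \sigma=\eps^{1/4},\qquad q=\tfrac94,\qquad \kappa=\tfrac52-q(1+\eps)=\tfrac14-\tfrac94\eps .
\]
\item The letters $c,C$ denote positive absolute constants. The constants $c_\eps,C_\eps$ may depend on $\eps$.
\item The cylindrical coordinates of a second point $y$ are $r_y,z_y$, and $S=\operatorname{diag}(1,1,-2)$.
\end{itemize}

\section{An expansion for the velocity}\label{sec:exp}

\subsection{A class of vorticities}

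For $0\le t<1$ and $\rho>0$, put
\[
\ell(t)=\big(\eps^2(1-t)\big)^{1/\eps},\qquad h(t,\rho)=\max\{\rho,\ell(t)\}^{-\eps}.
\]
Then
\begin{equation}\label{eq:ell}
\ell^{-\eps}=\frac1{\eps^2(1-t)}\ge\eps^{-2},\qquad (\log\ell)'=-\eps\,\ell^{-\eps}.
\end{equation}
Fix a Lipschitz function $\chi:\R\to[0,1]$ that is supported in $[\frac12,1]$ and is not identically zero. Let $\eta(s)=\min\{1,\max\{0,s-1\}\}$. Define $k=0$ for $z\le0$, and
\[
k(t,x)=\eps z^{-1-\eps}\,\chi(r/z)\,\eta(z/\ell(t))\,\big(1-\eta(2z)\big)\qquad\text{for }z>0 .
\]
Thus $k=\eps z^{-1-\eps}\chi(r/z)$ when $2\ell(t)\le z\le\frac12$, and $k$ vanishes unless
\begin{equation}\label{eq:suppk}
z/2\le r\le z,\qquad \ell(t)\le z\le1 .
\end{equation}
On each set $\{r\ge r_0\}$ with $r_0>0$, the function $k$ is bounded and Lipschitz in $x$, uniformly in $t$.

\begin{definition}
Let $\calC$ be the set of measurable functions $f$ on $[0,1)\times\R^3$ that are axisymmetric, are odd in $z$, and satisfy the following in $\{z>0\}$ for almost every $t$:
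\begin{itemize}
\item[(C1)] $f\ge k$;
\item[(C2)] $f=0$ unless $\ell(t)/8\le|x|\le2$;
\item[(C3)] $f\le\delta z^{-1-\eps}(z/r)^{3/4}$ where $r\le2z$;
\item[(C4)] $f\le\ell(t)^{-2}$ where $r>2z$;
\item[(C5)] $\displaystyle\int_{\{0<z<r<\rho\}}f^q\,r^{-1/2}\,dx\le\delta^q\rho^\kappa$ for every $\rho>0$.
\end{itemize}
\end{definition}

The set $\calC$ is convex and contains the odd extension of $k|_{z>0}$. It is bounded in $L^\infty_tL^q_x$ by (C2), (C3) and (C5), since $\frac34q<2$ and $q(1+\eps)<3$. By Fatou's lemma it is closed in $L^2((0,1)\times\R^3)$.

For $f\in\calC$ we define $\omega$ by \eqref{eq:f} and $u$ by the integral in \eqref{eq:vort}. Then $|\omega|=r|f|$, $\nabla\cdot\omega=0$ and $\nabla\times u=\omega$. The field $u$ is axisymmetric without swirl, with $u^r$ even and $u^z$ odd in $z$. Condition (C3) says that
\begin{equation}\label{eq:slender}
|\omega|\le\delta z^{-\eps}(r/z)^{1/4}\qquad\text{where }r\le2z .
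\end{equation}
For the rest of this section we fix a time at which (C1)--(C5) hold, and we omit it from the notation.

\begin{lemma}\label{lem:size}
For all $x\in\R^3$ and $\rho>0$,
\begin{equation}\label{eq:size}
\int_{|y|\le\rho}\frac{|\omega(y)|}{|x-y|^2}\,dy\le C\delta\rho\,h(\rho).
\end{equation}
In particular $|u|\le C\delta$ everywhere.
\end{lemma}

\begin{proof}
The integral vanishes if $\rho<\ell/8$. Otherwise $\rho^{-\eps}\le2h(\rho)$, and it suffices to prove the bound $C\delta\rho^{1-\eps}$. By symmetry we only integrate over $z_y>0$.

Where $r_y\le z_y$, we have $|\omega(y)|\le2\delta|y|^{-\eps}$ by \eqref{eq:slender}. By rearrangement, this region contributes at most
\[
2\delta\int_{|y|\le\rho}|y|^{-2-\eps}dy\le C\delta\rho^{1-\eps}.
\]

Where $r_y>z_y$, we first integrate in the angle $\varphi$ of $y$. With $d_\pm^2=(r\pm r_y)^2+(z-z_y)^2$,
\[
\int_0^{2\pi}\frac{d\varphi}{|x-y|^2}=\frac{2\pi}{d_-d_+}\le\frac{2\pi}{d_-r_y}.
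\]
This region therefore contributes at most $2\pi\iint r_yf\,d_-^{-1}\,dr_y\,dz_y$, taken over $0<z_y<r_y<\rho$. The exponent conjugate to $q$ is $q'=\frac95<2$. H\"older's inequality and (C5) bound the last integral by
\[
C\rho^{1-\frac1{2q}}\Big(\iint f^qr_y^{1/2}\Big)^{1/q}\Big(\iint d_-^{-q'}\Big)^{1/q'}
\le C\delta\,\rho^{1-\frac1{2q}}\,\rho^{\frac\kappa q}\,\rho^{1-\frac2q}=C\delta\rho^{1-\eps}.
\]
Taking $\rho=2$ in \eqref{eq:size} gives the bound for $u$.
\end{proof}

With $x=0$, the lemma gives
\begin{equation}\label{eq:mass}
\int_{|y|\le\rho}|\omega|\,dy\le C\delta\rho^3h(\rho).
\end{equation}

\subsection{The expansion}

The strain generated by the scales above $\rho$ is measured by
\[
A(\rho)=\frac3{8\pi}\int_{|y|>4\rho}\frac{r_y^2\,z_y}{|y|^5}\,f(y)\,dy .
\]
The integrand is nonnegative, so $A$ is nonnegative and nonincreasing in $\rho$.

\begin{lemma}\label{lem:A}
For $0<\rho'\le\rho$,
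\begin{gather}
h(\rho)\le C\big(A(\rho)+1\big),\qquad A(\rho)\le C_\eps h(\rho),\label{eq:Ah}\\
A(\rho')+1\le C\big(A(\rho)+1\big)(\rho/\rho')^{1/8}.\label{eq:slow}
\end{gather}
\end{lemma}

\begin{proof}
Let $m=4\max\{\rho,\ell\}$. If $m\le\frac12$, we use (C1) on $\{m<z_y<\frac12\}$ and integrate in $r_y$ first. This gives
\[
A(\rho)\ge c\,\eps\int_m^{1/2}z^{-1-\eps}dz=c\,(m^{-\eps}-2^\eps).
\]
The resulting inequality is trivial if $m>\frac12$. Since $m^{-\eps}\ge h(\rho)/2$, the first bound in \eqref{eq:Ah} follows.

The integrand of $A$ is at most $|\omega||y|^{-3}$. By \eqref{eq:mass}, a dyadic shell of radius $R$ contributes at most $C\delta h(R)\le C\delta R^{-\eps}$, and by (C2) it contributes nothing if $R<c\ell$. Summing over the shells gives the second bound in \eqref{eq:Ah}. It also gives
\[
A(\rho')-A(\rho)\le C\delta\,h(\rho')\big(1+\log(\rho/\rho')\big).
\]
Now \eqref{eq:slow} follows from $h(\rho')\le(\rho/\rho')^\eps h(\rho)$ and the first bound in \eqref{eq:Ah}.
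\end{proof}

\begin{lemma}[Expansion of the velocity]\label{lem:key}
Let $x\ne0$, and write $A=A(|x|)$ and $h=h(|x|)$. Then
\begin{equation}\label{eq:K1}
|u(x)-ASx|\le C\delta h|x| ,
\end{equation}
and, if $r>0$,
\begin{equation}\label{eq:K2}
\Big|\frac{u^r(x)}r-A\Big|\le C\delta h .
\end{equation}
If moreover $0<r\le\frac32z$ and $d=|x-x'|$ satisfies $0<d\le\min\{r,|x|/100\}$, then
\begin{equation}\label{eq:K3}
|u(x)-u(x')-AS(x-x')|\le C\delta h\,d\,\Big(1+(r/z)^{1/4}\log\frac rd\Big).
\end{equation}
\end{lemma}

\begin{proof}
Let $\rho=|x|$. Split $u=u_{\rm in}+u_{\rm out}$ according to whether $|y|\le4\rho$ or $|y|>4\rho$ in \eqref{eq:vort}. On the axis,
\[
u_{\rm out}(se_3)=-\frac{e_3}{4\pi}\int_{|y|>4\rho}\frac{r_y^2f(y)}{|se_3-y|^3}\,dy .
\]
At $s=0$ this vanishes, because $f$ is odd, and its derivative in $s$ is $-2Ae_3$. Since $u_{\rm out}$ is divergence-free and axisymmetric without swirl, $\nabla u_{\rm out}(0)=AS$. In the ball of radius $2\rho$, a dyadic summation of \eqref{eq:mass} gives
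\[
|\nabla^2u_{\rm out}|\le C\int_{|y|>4\rho}|\omega||y|^{-4}dy\le C\delta h/\rho .
\]
Hence $|\nabla u_{\rm out}-AS|\le C\delta h$ in that ball. Also $|u_{\rm in}|\le C\delta h\rho$ by Lemma \ref{lem:size}. This proves \eqref{eq:K1}, and it reduces \eqref{eq:K3} to an estimate for $u_{\rm in}(x)-u_{\rm in}(x')$.

Suppose that $r\le\frac32z$. The ball $B=\{|y-x|\le\rho/20\}$ lies in $\{r_y\le2z_y,\ z_y\ge\rho/2\}$. By (C2), $\omega$ vanishes on $B$ unless $\rho\ge\ell/9$. So \eqref{eq:slender} yields
\[
|\omega(y)|\le C\delta h\Big(\frac{r+|x-y|}\rho\Big)^{1/4}\qquad\text{for }y\in B .
\]
In the region $|x-y|\le2d$ we estimate the two kernels separately and obtain $C\delta hd$. Elsewhere, the difference of the kernels is at most $Cd|x-y|^{-3}$. The remaining part of $B$ thus contributes at most
\[
C\delta hd\int_{2d}^{\rho/20}\Big(\frac{r+s}\rho\Big)^{1/4}\frac{ds}s\le C\delta hd\Big(1+(r/z)^{1/4}\log\frac rd\Big).
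\]
The set $\{|y|\le4\rho\}\setminus B$ contributes at most $Cd\rho^{-3}\int_{|y|\le4\rho}|\omega|\le C\delta hd$. This proves \eqref{eq:K3}.

If $r\ge|x|/100$, then \eqref{eq:K2} follows from \eqref{eq:K1}. Otherwise we may assume that $z>0$ and apply \eqref{eq:K3} with $x'=ze_3$. In this case $d=r$ and $u(x')$ is parallel to $e_3$.
\end{proof}

\section{Estimates along particle trajectories}\label{sec:traj}

Fix $f\in\calC$. By (C2), (C4) and \eqref{eq:slender}, the vorticity is bounded on $[0,t_0]\times\R^3$ for each $t_0<1$, uniformly over $\calC$. So $u$ is log-Lipschitz there, and it has a unique flow $\Phi$ of volume-preserving homeomorphisms. The flow commutes with the rotations about the axis and with the reflection in $\{z=0\}$. It preserves the axis, the plane $\{z=0\}$ and each half-space. By Lemma \ref{lem:size},
\begin{equation}\label{eq:disp}
|\Phi(t,\xi)-\Phi(s,\xi)|\le C\delta|t-s| .
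\end{equation}

\subsection{One particle}

Along a trajectory we write $r(t),z(t)$ for its coordinates, and we set
\[
a(t)=A(t,|\Phi(t,\xi)|),\qquad w(t)=\log\frac{r(t)}{z(t)} .
\]
Lemma \ref{lem:key} and \eqref{eq:Ah} give, for almost every $t$,
\begin{align}
|(\log r)'-a|&\le C\delta(a+1)&&\text{if }r>0,\label{eq:r}\\
|(\log z)'+2a|&\le C\delta(a+1)&&\text{if }z>0\text{ and }r\le3z .\label{eq:z}
\end{align}

\begin{lemma}\label{lem:one}
Let $0\le t_1\le t_2<1$.
\begin{enumerate}
\item[(i)] Every trajectory satisfies $r(t_2)\ge e^{-C\delta}r(t_1)$.
\item[(ii)] Suppose that $0<r(t_2)\le2z(t_2)$. Then $r\le3z$ on $[0,t_2]$, and $W=w(t_2)-w(t_1)$ satisfies
\[
W\ge2\int_{t_1}^{t_2}a\,dt-C\delta,\qquad
\Big|\log\frac{z(t_2)}{z(t_1)}+\frac23W\Big|\le C\delta(|W|+1).
\]
\item[(iii)] At almost every time at which $r\le3z$ and $0<z\le\ell$,
\[
(\log z)'\le-c\,\ell^{-\eps}<(\log\ell)' .
\]
\end{enumerate}
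\end{lemma}

\begin{proof}
Part (i) follows from \eqref{eq:r}, which gives $(\log r)'\ge a/2-C\delta$.

For (ii), note that $w'\ge2a-C\delta$ as long as $r\le3z$. Going backward from $t_2$, we therefore have $w\le\log2+C\delta<\log3$, so the condition $r\le3z$ is never lost. This also gives the first inequality. With $I=\int_{t_1}^{t_2}a\,dt$, integration of \eqref{eq:r} and \eqref{eq:z} gives
\[
W=3I+O(\delta(I+1)),\qquad \log\frac{z(t_2)}{z(t_1)}=-2I+O(\delta(I+1)).
\]
Since $I\le|W|+1$, the second inequality follows.

In (iii) we have $|\Phi|\le4\ell$, so $a+1\ge c\ell^{-\eps}$ by \eqref{eq:Ah}. By \eqref{eq:z}, $(\log z)'\le2-(a+1)$. We conclude with \eqref{eq:ell}.
\end{proof}

\subsection{Two particles}

Put
\[
\lambda(r)=10^{-4}\,r\min\{r/4,1\}^\sigma .
\]
The next lemma says that particles starting within distance $\lambda(r)$ of each other reach the cone together.

\begin{lemma}\label{lem:two}
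Suppose that $k(s,\Phi(s,\xi))>0$ and $|\xi-\xi'|\le\lambda(r_\xi)$. Then
\[
|\Phi(s,\xi)-\Phi(s,\xi')|\le r(s)/100,
\]
where $r(s)$ refers to the trajectory of $\xi$.
\end{lemma}

\begin{proof}
All of $r,z,a,w$ refer to the trajectory of $\xi$. By \eqref{eq:suppk} and \eqref{eq:disp}, $|\xi|\le2$. Since $w(s)\le0$, Lemma \ref{lem:one}(ii) gives
\[
w(t)\le C\delta-2\int_t^sa\,dt'\qquad\text{for }0\le t\le s .
\]
It follows that $r\le\frac32z$ on $[0,s]$, and that
\begin{equation}\label{eq:ints}
\int_0^s(a+1)(r/z)^{1/4}dt\le C,\qquad \int_0^s(a+1)\,dt\le C\log\frac4{r_\xi}.
\end{equation}

We may assume that $\xi'\ne\xi$. Let $d(t)=|\Phi(t,\xi)-\Phi(t,\xi')|$ and $Y=\log(r/d)$. As long as $Y\ge\log100$, we can use \eqref{eq:K3}. The largest eigenvalue of $S$ is $1$, so
\[
(\log d)'\le a+C\delta(a+1)\big(1+(r/z)^{1/4}Y\big).
\]
Subtracting this from the lower bound in \eqref{eq:r} cancels the leading term:
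\[
Y'\ge-C\delta(a+1)\big(1+(r/z)^{1/4}Y\big).
\]
Gronwall's inequality and \eqref{eq:ints} now give
\[
Y(t)\ge\tfrac23Y(0)-C\delta\log(4/r_\xi).
\]
By assumption $Y(0)\ge\log10^4+\sigma\log(4/r_\xi)$, and $\frac23\sigma\ge C\delta$ for small $\eps$. Hence $Y(t)\ge\frac23\log10^4>\log100$. By continuity this holds on all of $[0,s]$.
\end{proof}

\section{Construction of the solution}\label{sec:constr}

\subsection{The transported majorant}

Fix a smooth, locally finite partition of unity $\{\psi_j\}$ on the half-plane $\{(r,z):r>0\}$, with compact supports and bounded overlap, such that
\[
\operatorname{diam}\supp\psi_j\le\lambda(r),\qquad|\nabla\psi_j|\le C/\lambda(r)\qquad\text{at each }(r,z)\in\supp\psi_j .
\]
Such a partition is obtained by cutting each strip $2^n\le r\le2^{n+1}$ into squares whose side is a small multiple of $\lambda(2^n)$. We regard the $\psi_j$ as axisymmetric functions on $\R^3$.

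Given $f\in\calC$ with flow $\Phi$, define
\[
g(\xi)=\sup_{0\le s<1}k(s,\Phi(s,\xi)),\qquad m_j=\max_{\supp\psi_j}g,\qquad F=\sum_jm_j\psi_j .
\]
By Lemma \ref{lem:one}(i), \eqref{eq:disp} and the properties of $k$, the function $g$ is finite and continuous away from the axis. There, $F$ is smooth and $F\ge g$. If $m_j>0$, then $\supp\psi_j$ contains a point with $r\le\frac32z$, by Lemma \ref{lem:one}(ii), and so it lies in $\{z>0\}$. Let $f_0$ be the odd extension of $F|_{z>0}$, and define $\calT f$ by
\[
(\calT f)(t,\Phi(t,\xi))=f_0(\xi).
\]
Then $\calT f$ is axisymmetric and odd in $z$. Taking $s=t$ in the definition of $g$ shows that it satisfies (C1).

\subsection{A priori estimates}

We enlarge the region \eqref{eq:suppk} slightly, to
\[
D(s)=\big\{z/3\le r\le\tfrac43z,\ \ \ell(s)/2\le z\le\tfrac{11}{10}\big\}.
\]
We call $s$ a \emph{visit} of a trajectory if $\Phi(s,\xi)\in D(s)$.

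Let $\xi\in\supp\psi_j$. Suppose that $\xi'\in\supp\psi_j$ lies in the same meridional half-plane, and that $k(s,\Phi(s,\xi'))>0$. Apply Lemma \ref{lem:two} with base point $\xi'$. At time $s$, the coordinates $r$ and $z$ of the two particles agree to within one percent. Hence $s$ is a visit of the trajectory of $\xi$, and
\begin{equation}\label{eq:mj}
m_j\le M(\xi):=\sup\big\{2\eps z(s)^{-1-\eps}:\ s\text{ is a visit of the trajectory of }\xi\big\},
\end{equation}
where $\sup\emptyset=0$. In particular, $f_0\le M$ in $\{z>0\}$.

\begin{lemma}\label{lem:visit}
There is an absolute constant $C_1$ such that the following holds with $\nu=\frac23+C_1\delta$. Let $s$ be a visit of a trajectory, let $t\in[0,1)$, and let $x=\Phi(t,\xi)$ have coordinates $r,z$. Then $\ell(t)/8\le|x|\le2$, and:
\begin{enumerate}
\item[(i)] if $s\ge t$, then $r\le\frac32z$ and $z\ge\ell(t)/2$;
\item[(ii)] if $r\le2z$, then $z(s)^{-1-\eps}\le Cz^{-1-\eps}(z/r)^\nu$;
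\item[(iii)] if $r>2z$, then $z(s)\ge\ell(t)/2$ and $z(s)\ge c_\eps r$.
\end{enumerate}
\end{lemma}

\begin{proof}
The bound $|x|\le2$ follows from \eqref{eq:disp}, because $|\Phi(s,\xi)|\le\frac{11}6$.

\emph{The case $s\ge t$.} By Lemma \ref{lem:one}(ii), $r(t')\le\frac43e^{C\delta}z(t')\le\frac32z(t')$ for all $t'\le s$. If $z(t)<\ell(t)/2$, then $z/\ell$ would decrease on $[t,s]$ by Lemma \ref{lem:one}(iii). This contradicts $z(s)\ge\ell(s)/2$, and (i) is proved. Next, $W=w(s)-w(t)$ lies between $-C\delta$ and $\log(z/r)+\log\frac43$. Lemma \ref{lem:one}(ii) gives
\[
z(s)\ge c\,z\,(r/z)^{\frac23+C\delta},
\]
which implies (ii) because $\eps\le\delta$.

\emph{The case $s<t$.} Lemma \ref{lem:one}(i) gives $|x|\ge r\ge e^{-C\delta}\ell(s)/6\ge\ell(t)/8$. If $r\le2z$, then $-C\delta\le w(t)-w(s)\le\log6$. So $z(s)\ge cz$ by Lemma \ref{lem:one}(ii), and (ii) holds.

Finally, suppose that $r>2z$. By (i) we must have $s<t$, and so $z(s)\ge\ell(s)/2\ge\ell(t)/2$. By \eqref{eq:K2} and \eqref{eq:Ah}, $(\log r)'\le C_\eps r^{-\eps}$ along the trajectory. Therefore
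\[
r(t)^\eps\le r(s)^\eps+C_\eps(1-s)=r(s)^\eps+C_\eps\eps^{-2}\ell(s)^\eps\le C_\eps z(s)^\eps .
\]
This completes the proof of (iii).
\end{proof}

\begin{proposition}\label{prop:self}
The map $\calT$ sends $\calC$ into $\calC$. Moreover, for every $t<1$,
\begin{equation}\label{eq:point}
r\,|\calT f(t,x)|\le C_\eps|x|^{-\eps}.
\end{equation}
\end{proposition}

\begin{proof}
Write $\tilde f=\calT f$ and work in $\{z>0\}$. By \eqref{eq:mj} and Lemma \ref{lem:visit}, $\tilde f$ satisfies (C2), and
\begin{align}
\tilde f&\le C\eps z^{-1-\eps}(z/r)^\nu&&\text{where }r\le2z,\label{eq:ft1}\\
\tilde f&\le\min\{8\eps\,\ell(t)^{-1-\eps},\ C_\eps r^{-1-\eps}\}&&\text{where }r>2z .\label{eq:ft2}
\end{align}
For small $\eps$ we have $\nu\le\frac34$ and $\eps\ll\delta$. So these bounds imply (C3), (C4) and \eqref{eq:point}.

It remains to prove (C5). Fix $\rho>0$ and consider the weight
\[
G(t,x)=r^{-1/2}\,\big(1-\eta(z/r)\big)\,\mathbf 1_{\{r<\rho e^{1-t}\}},\qquad z>0 .
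\]
It equals $r^{-1/2}$ on $\{0<z<r<\rho\}$, and it vanishes unless $z\le2r$ and $|x|\le7\rho$. Let
\[
b(t)=\tfrac14\big(A(t,7\rho)+1\big),\qquad E=\{r\le z\le2r,\ |x|\le7\rho\}.
\]
Along any trajectory $(\log r)'\ge a/2-C\delta>-1$, so the indicator function in $G$ can only jump down. Where $G>0$ we have $a\ge A(t,7\rho)$, because $A$ is nonincreasing in the radius. Hence \eqref{eq:r} and \eqref{eq:z} give, apart from that downward jump,
\[
\frac d{dt}G(t,\Phi)\le(1-b)\,G(t,\Phi)+C(a+1)\,r^{-1/2}\,\mathbf 1_E(\Phi).
\]
We integrate this inequality in time, multiply by $f_0(\xi)^q$, and integrate over $\{z_\xi>0\}$. Since $\Phi$ preserves volume, $Q(t)=\int_{z>0}\tilde f^qG\,dx$ satisfies
\begin{equation}\label{eq:Q}
Q(t)\le e\,Q(0)+C\int_0^te^{-\int_s^tb}\int_E\big(A(s,|x|)+1\big)\,\tilde f(s,x)^q\,r^{-1/2}\,dx\,ds .
\end{equation}

On the region $\frac12\le r/z\le2$, the bound \eqref{eq:ft1} gives $\tilde f^qr^{-1/2}\le C\eps^q|x|^{\kappa-3}$. By \eqref{eq:slow}, and because $\kappa-\frac18\ge\frac1{16}$, the inner integral in \eqref{eq:Q} is at most
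\[
C\eps^q\,b(s)\int_{|x|\le7\rho}(\rho/|x|)^{1/8}\,|x|^{\kappa-3}dx\le C\eps^q\rho^\kappa\,b(s).
\]
At $t=0$, Lemma \ref{lem:visit}(i) shows that $\tilde f$ vanishes for $r>\frac32z$. So the same pointwise bound gives $Q(0)\le C\eps^q\rho^\kappa$. Since $\int_0^tb(s)e^{-\int_s^tb}ds\le1$, we conclude that
\[
Q(t)\le C\eps^q\rho^\kappa\le\delta^q\rho^\kappa .\qedhere
\]
\end{proof}

\subsection{Existence of a fixed point}

\begin{proposition}\label{prop:fixed}
There is $f\in\calC$ with $\calT f=f$.
\end{proposition}

\begin{proof}
The set $\calC$ is a nonempty, closed, bounded and convex subset of $L^2((0,1)\times\R^3)$, so it is weakly sequentially compact. We show that $\calT$ maps weakly convergent sequences in $\calC$ to strongly convergent ones, with the correct limit. Then $\calT$ is continuous and has compact image, and Schauder's theorem applies.

Let $f_n\rightharpoonup f$ in $\calC$, and fix $t_0<1$. On $[0,t_0]$ the vorticities $\omega_n$ are uniformly bounded, have a common compact support, and converge weakly-$*$ to $\omega$. Hence the $u_n$ have a common log-Lipschitz modulus, and
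\[
\int_{t_1}^{t_2}u_n(t,x)\,dt\to\int_{t_1}^{t_2}u(t,x)\,dt\qquad\text{for all }x\text{ and }0\le t_1\le t_2\le t_0 .
\]
By approximation with step functions, the same holds with $x$ replaced by any continuous curve. So every uniform limit of trajectories of $u_n$ is a trajectory of $u$. The Arzel\`a--Ascoli theorem and uniqueness of trajectories give $\Phi_n\to\Phi$ locally uniformly on $[0,t_0]\times\R^3$, and the same for the inverse maps. By \eqref{eq:disp}, $\Phi_n\to\Phi$ uniformly on $[0,1)\times K$ for each compact set $K$.

Trajectories that start in $\{r\ge2r_0\}$ stay in $\{r\ge r_0\}$, where $k$ is uniformly Lipschitz. Thus $g_n\to g$ locally uniformly away from the axis. Each coefficient $m_j$ converges, and so $\calT f_n\to\calT f$ at every point off the axis. These functions have a common compact support and are bounded in $L^q$ with $q>2$. Therefore they converge in $L^2$.
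\end{proof}

From now on, $f=\calT f$ is a fixed point, and $\omega$, $u$, $\Phi$ are its vorticity, velocity and flow.

\subsection{H\"older regularity}

\begin{proposition}\label{prop:holder}
The initial vorticity $\omega_0=f_0J$ is smooth away from the axis and is supported in $\{|x|\le2,\ |z|\ge\ell(0)/2\}$. It belongs to $C^\beta(\R^3)$, where
\[
\beta=\frac{1-\nu}{1+\sigma}\longrightarrow\frac13\qquad\text{as }\eps\to0 .
\]
\end{proposition}

\begin{proof}
The statement about the support follows from \eqref{eq:mj} and Lemma \ref{lem:visit} with $t=0$. The same lemma gives $M\le C_\eps r^{-\nu}$. By \eqref{eq:mj} and the bounds for the partition of unity,
\[
|\omega_0|\le C_\eps r^{1-\nu},\qquad|\nabla\omega_0|\le C_\eps r^{-\nu-\sigma}.
\]
Let $d=|x-x'|\le1$ and $R=\max\{r_x,r_{x'}\}$. We may assume that $R\le3$, since otherwise $\omega_0$ vanishes at both points. If $d\ge\frac14R^{1+\sigma}$, the first bound gives
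\[
|\omega_0(x)-\omega_0(x')|\le C_\eps R^{1-\nu}\le C_\eps d^\beta .
\]
Otherwise the segment from $x$ to $x'$ lies in $\{r\ge R/2\}$, and the second bound gives
\[
|\omega_0(x)-\omega_0(x')|\le C_\eps R^{-\nu-\sigma}d\le C_\eps d^\beta .\qedhere
\]
\end{proof}

\section{Finite time collision}\label{sec:coll}

We use the classical theory in the following form \cite[Theorems 4.2 and 4.3]{MB}. If $\omega_0\in C^\beta(\R^3)$ is divergence-free and compactly supported, with $0<\beta<1$, then \eqref{eq:vort} has a unique solution on a maximal interval $[0,T_*)$ whose velocity is bounded in $C^{1,\beta}$ on compact time intervals. If $T_*<\infty$, then $\int_0^{T_*}\nrm{\omega}_{L^\infty}dt=\infty$.

\subsection{Collapse of a segment}

\begin{proof}[Proof of Theorem \ref{thm:A}]
Choose $\eps$ so small that $\beta>\alpha$ and $\eps<1-\gamma$.

\medskip
\noindent\emph{Step 1: the fixed point is a classical solution.} By \eqref{eq:point}, (C2) and \eqref{eq:ell},
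\begin{equation}\label{eq:typeI}
|\omega(t,x)|\le C_\eps\min\big\{|x|^{-\eps},\,(1-t)^{-1}\big\}\,\mathbf 1_{\{|x|\le2\}} .
\end{equation}
This gives property 4. It also shows that $u$ is bounded in $W^{1,p}(\R^3)$, uniformly in $t<1$, for every $2\le p<3/\eps$.

Since $f$ is carried by the volume-preserving flow of $u$, we have $\partial_tf+\nabla\cdot(uf)=0$ in distributions. Axisymmetry of $u$ means that $J\cdot\nabla u=u\cdot\nabla J$. Multiplying the equation for $f$ by $J$, we obtain
\[
\partial_t\omega+\nabla\cdot(u\otimes\omega)=f\,u\cdot\nabla J=\omega\cdot\nabla u .
\]
Thus $\partial_tu=-\mathbb P(u\cdot\nabla u)$, where $\mathbb P$ is the Leray projection. In particular, $\partial_tu$ is bounded in $L^2$. By interpolation, $u$ extends to an element of $C([0,1];L^2\cap C^\gamma)$.

Let $v$ be the classical solution with initial vorticity $\omega_0\in C^\beta$, and let $T_*$ be its maximal time. The regularity just obtained justifies the energy estimate
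\[
\frac d{dt}\nrm{u-v}_{L^2}^2\le2\nrm{\nabla v}_{L^\infty}\nrm{u-v}_{L^2}^2 .
\]
So $u=v$ for $t<\min\{1,T_*\}$. By \eqref{eq:typeI} and the continuation criterion, $T_*\ge1$. Since $\beta>\alpha$, interpolation gives $u\in C([0,1);C^{1,\alpha})$.

\medskip
\noindent\emph{Step 2: the collision.} By \eqref{eq:disp}, $\Phi(t,\cdot)$ converges uniformly as $t\to1$ to a continuous map $\Phi(1,\cdot)$. Consider a particle on the axis with $0<z(0)\le\ell(0)$. By Lemma \ref{lem:one}(iii), it satisfies $z(t)\le\ell(t)$ for all $t<1$. Hence it reaches the origin at time $1$. The same holds for its mirror image.

By Lemma \ref{lem:one}(i), no particle off the axis reaches the origin. On the axis, $\Phi(1,\cdot)$ is odd, nondecreasing, and at bounded distance from the identity. Therefore the preimage of the origin is a segment $\Sigma=\{r=0,\ |z|\le z_*\}$ with $z_*\ge\ell(0)$.

A trajectory starting outside $\Sigma$ stays at a positive distance from the origin on $[0,1]$. By \eqref{eq:typeI}, $u$ is log-Lipschitz away from the origin, uniformly up to $t=1$. So two such trajectories cannot meet, and $\Phi(1,\cdot)$ is injective on $\R^3\setminus\Sigma$. The map $\Phi(1,\cdot)$ is proper by \eqref{eq:disp}. It is onto, because it is a uniform limit of surjections with uniformly bounded displacement. It is therefore a homeomorphism from $\R^3\setminus\Sigma$ onto $\R^3\setminus\{0\}$.

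\medskip
\noindent\emph{Step 3: conclusion.} Since $f\ge k$, the support of $\omega(t)$ contains points with $r\le z=2\ell(t)$, together with their mirror images. This gives property 3. Finally, we replace $u(t,x)$ by $Lu(t,x/L)$ with $L=2/\ell(0)$. This is again a solution on $[0,1)$. It has property 1 by Proposition \ref{prop:holder}, and property 2 by Step 2. Properties 3 and 4 are unaffected, apart from the value of the constant.
\end{proof}

\subsection{Formation of discontinuities}

\begin{proof}[Proof of Theorem \ref{thm:B}]
For $t<1$, the function $\Theta(t)=\Theta_0\circ\Phi(t,\cdot)^{-1}$ is compactly supported and belongs to $C^{1,\alpha}$. For $x\ne0$, every limit point of $\Phi(t,\cdot)^{-1}(x)$ as $t\to1$ is mapped to $x$ by $\Phi(1,\cdot)$, and there is only one such point. Hence $\Theta(t)$ converges pointwise on $\R^3\setminus\{0\}$ to the continuous function
\[
\Theta(1)=\Theta_0\circ\Phi(1,\cdot)^{-1}.
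\]
The convergence also holds in $L^2$, by dominated convergence.

Let $\xi\in\Sigma$, and take points $\xi_n\to\xi$ off the axis. Then $x_n=\Phi(1,\xi_n)$ is nonzero and tends to $0$, while $\Theta(1,x_n)=\Theta_0(\xi_n)\to\Theta_0(\xi)$. Thus every value that $\Theta_0$ takes on $\Sigma$ is a limit value of $\Theta(1)$ at the origin. A continuous representative would have to agree with $\Theta(1)$ everywhere on $\R^3\setminus\{0\}$, so there is none.

Finally, regard $(u,\Theta)$ as a vector field on $\R^3\times\mathbb T$ that is independent of the last variable. It is divergence-free, has finite energy, and solves the Euler equations with the same pressure as $u$.
\end{proof}

\end{document}
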